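\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Conj}[Th]{Conjecture}
\newtheorem{Rem}[Th]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Heisenberg ferromagnet and regular graphs]{The quantum Heisenberg ferromagnet, the interchange process and the extremality of the complete graph}
\author{Claude}
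\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 05C35. Secondary: 82B10, 82B20, 60K35}
\keywords{regular graphs, partition functions, Heisenberg model, interchange process, stable polynomials}

\begin{abstract}
Let $Z(G)$ be the partition function of the quantum Heisenberg ferromagnet on a graph $G$, for any spin, temperature and magnetic field. We prove that every $d$-regular simple graph $G$ on $n$ vertices satisfies
$$Z(G)\leq Z(K_{d+1})^{n/(d+1)},$$
together with the corresponding bound for every degree sequence, and we determine the cases of equality. Inequalities of this form were proved for the Widom-Rowlinson model by Cohen, Perkins and Tetali, and for classical ferromagnets by Sah, Sawhney, Stoner and Zhao. The known methods rest on conditioning on spins, which is not available for a quantum system. We use instead a maximum principle in the external fields and a correlation inequality that comes from stable polynomials. It follows that cliques maximize the expectation of $2^{\#\mathrm{cycles}}$ in the interchange process, and that on every $d$-regular graph the mean-field formula gives the pressure up to $O(\log d/d)$, uniformly in the temperature.
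\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite simple graph with vertex set $V_G$ and edge set $E_G$, and let $d_u$ be the degree of the vertex $u$. For a symmetric $q\times q$ matrix $H$ with non-negative entries put
$$\hom(G,H)=\sum_{\varphi:V_G\to\{1,\dots,q\}}\ \prod_{uv\in E_G}H(\varphi(u),\varphi(v)).$$
This is the partition function of a classical spin system on $G$. A basic problem of the area is to find the $d$-regular graph with the largest partition function per vertex; see the survey \cite{Zhao2}.

For the hard-core model the answer is $K_{d,d}$, by the theorems of J.~Kahn \cite{Kahn} and Y.~Zhao \cite{Zhao1}. D.~Galvin and P.~Tetali \cite{GalTet} showed that among bipartite graphs $K_{d,d}$ wins for every $H$. For the Widom-Rowlinson model the answer is $K_{d+1}$. This was proved by E.~Cohen, W.~Perkins and P.~Tetali \cite{CPT}. A second proof, by these authors and P.~Csikv\'ari \cite{CCPT}, gave a family of further models with the same maximizer and raised the question of how far the extremality of the complete graph extends. The strongest general answer is due to A.~Sah, M.~Sawhney, D.~Stoner and Y.~Zhao, and covers all classical ferromagnets.

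\begin{Th}\label{classical}\cite[Theorem 1.14]{SSSZ} If $H$ is positive semidefinite, then for every simple graph $G$ we have
$$\hom(G,H)\leq\prod_{u\in V_G}\hom(K_{d_u+1},H)^{1/(d_u+1)}.$$
\end{Th}

Recently J.~Lee and J.~Seo \cite{LS} proved the reverse inequality for matrices $H$ with only one positive eigenvalue.

In this paper we show that the phenomenon is not confined to classical systems: it holds for the standard quantum model of ferromagnetism.

\begin{Def} Let $S\in\{\frac12,1,\frac32,\dots\}$. Place a copy of $\mathbb{C}^{2S+1}$ at every vertex of $G$, and let $\bS_u=(S^x_u,S^y_u,S^z_u)$ be the spin-$S$ matrices acting on the factor $u$ of the tensor product. The partition function of the \emph{Heisenberg ferromagnet} at inverse temperature $\beta\geq 0$ and field $h\in\mathbb{R}$ is
$$Z(G)=Z_S(G;\beta,h)=\tr\exp\Big(\beta Q_G+h\sum_{u\in V_G}S^z_u\Big),\qquad Q_G=\sum_{uv\in E_G}\bS_u\cdot\bS_v.$$
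\end{Def}

\begin{Th}\label{main} For every spin $S$, all $\beta\geq 0$ and $h\in\mathbb{R}$, and every simple graph $G$ we have
$$Z(G)\leq\prod_{u\in V_G}Z(K_{d_u+1})^{1/(d_u+1)}.$$
In particular, if $G$ is $d$-regular on $n$ vertices, then
$$Z(G)\leq Z(K_{d+1})^{n/(d+1)}.$$
For $\beta>0$ equality holds if and only if every component of $G$ is complete.
\end{Th}

As far as we know, this is the first solution of the extremal problem at all temperatures for an interacting quantum spin system. The right-hand side is explicit, since the model on a complete graph can be diagonalized; see B.~T\'oth \cite{Toth1} and O.~Penrose \cite{Pen}. Comparisons with a complete graph were studied before by G.~Alon and G.~Kozma \cite{AK}. Theirs are operator inequalities against the complete graph on all of $V_G$, with a constant that depends on $G$.

For $S=\frac12$ the theorem has a purely combinatorial form. In the \emph{interchange process} every vertex of $G$ holds a marble, and every edge swaps the marbles at its ends at the times of an independent Poisson process of rate $1$. Let $\pi_t$ be the resulting permutation at time $t$, and let $c(\pi_t)$ be its number of cycles, fixed points included.

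\begin{Cor}\label{interchange} For every $d$-regular simple graph $G$ on $n$ vertices and every $t\geq0$ we have
$$\Ex_G\,2^{c(\pi_t)}\leq\big(\Ex_{K_{d+1}}2^{c(\pi_t)}\big)^{n/(d+1)}.$$
The same holds with $\prod_{\gamma}(1+\lambda^{|\gamma|})$ in place of $2^{c(\pi_t)}$, where $\lambda>0$ and $\gamma$ runs over the cycles of $\pi_t$.
\end{Cor}

The idea of the proof is as follows. We give every vertex its own external field, as in \cite{SSSZ}, and choose the fields so that the ratio of the two sides is as large as possible. At such a maximum the total spin of $G$ fluctuates no more than it does in the cliques. In a clique all of the correlation sits on edges, while in $G$ a part of it is spent on non-adjacent pairs. If this part is non-negative, then the ratio cannot grow with $\beta$, and at $\beta=0$ it equals $1$. The required sign is delicate, since the usual second Griffiths inequality is false for this model \cite{HS}. We obtain it from the theory of stable polynomials.

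Section~\ref{half} treats spin $\frac12$. In Section~\ref{extension} we pass to all spins, allow weights on the edges, and deduce a sharp estimate for the error of mean-field theory. Section~\ref{comparison} explains the relation to Theorem~\ref{classical} and to other earlier work.

\section{Proof of Theorem~\ref{main} for spin $1/2$}\label{half}

Let $\Omega$ be a finite set. The space $(\mathbb{C}^2)^{\otimes\Omega}$ has a standard basis indexed by the subsets $\sigma\subseteq\Omega$, where $\sigma$ is the set of down spins. We write $M(\tau,\sigma)$ for the entries of an operator $M$ in this basis. Let $\bs=(s^x,s^y,s^z)$ be one half of the Pauli matrices, so that $s^z=\diag(\frac12,-\frac12)$, and let $\bs_i$ be their action on the factor $i$. A permutation $\pi$ of $\Omega$ gives an operator $U_\pi$ that permutes the factors. If $T_{ij}$ is the operator of the transposition of $i$ and $j$, then
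\begin{equation}\label{dirac}
\bs_i\cdot\bs_j=\tfrac12T_{ij}-\tfrac14I\quad(i\neq j),\qquad \bs_i\cdot\bs_i=\tfrac34I.
\end{equation}

\begin{Def} A \emph{stirring operator} is a non-zero limit of positive multiples of products of operators of the form $(1-p)I+pT_{ij}$ with $0\leq p\leq1$.
\end{Def}

A stirring operator $M$ is a non-negative combination of the $U_\pi$. So it has non-negative entries, it preserves $|\sigma|$, and $M(\emptyset,\emptyset)>0$. Moreover, it commutes with $g^{\otimes\Omega}$ for every $2\times2$ matrix $g$, and with the total spin $\bY=\sum_i\bs_i$. Products and non-zero limits of stirring operators are stirring operators. We have $e^{aT_{ij}}=(\cosh a)I+(\sinh a)T_{ij}$, so by \eqref{dirac} and the Lie product formula $\exp(\sum_{i<j} a_{ij}\,\bs_i\cdot\bs_j)$ is a symmetric stirring operator whenever all $a_{ij}\geq0$.

Our external fields will be matrices. Let $\cP$ be the compact set of Hermitian positive semidefinite $2\times2$ matrices whose largest eigenvalue is $1$. If $g\in\cP$ has eigenvalues $1$ and $t$, then put $g^*=\diag(1,t)$. We call $g$ \emph{aligned} if $g=g^*$.

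\begin{Lemma}\label{align} If $M$ is a symmetric stirring operator and $g_i\in\cP$ for $i\in\Omega$, then
$$\tr\Big(M\bigotimes_ig_i\Big)\leq\tr\Big(M\bigotimes_ig_i^*\Big),$$
with equality if all the $g_i$ are equal.
\end{Lemma}

\begin{proof} Both traces are real. Write $g_i^*=\diag(1,t_i)$. The number $\tr(U_\pi\bigotimes_ig_i)$ is the product, over the cycles $\gamma$ of $\pi$, of the traces $\tr g_\gamma$, where $g_\gamma$ is the product of the $g_i$ along $\gamma$. The singular values $\mu,\mu'$ of $g_\gamma$ are at most $1$, and $\mu\mu'=\prod_{i\in\gamma}t_i$. Therefore
$$|\tr g_\gamma|\leq\mu+\mu'\leq1+\mu\mu'=\tr\prod_{i\in\gamma}g_i^*,$$
and the inequality follows by summing over $\pi$. For the last claim, conjugate by $U^{\otimes\Omega}$, where $U$ is a unitary matrix diagonalizing the common value of the $g_i$.
\end{proof}

Given a symmetric stirring operator $M$ and $X=\bigotimes_ig_i$ with $Z=\tr(MX)>0$, define for Hermitian $A$
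\begin{equation}\label{average}
\av{A}=\frac{\operatorname{Re}\tr(MAX)}{Z}=\frac{\tr\big(M(AX+XA)\big)}{2Z}.
\end{equation}
Thus $\av{\bs_i}$ is a vector in $\mathbb{R}^3$. The next lemma is our correlation inequality.

\begin{Lemma}\label{correlation} Let $M$ be a symmetric stirring operator, and let $X=\bigotimes_k\diag(1,t_k)$ with all $t_k\geq0$. Then for $i\neq j$ we have
$$\av{\bs_i\cdot\bs_j}-\av{\bs_i}\cdot\av{\bs_j}\ \geq\ \frac{t_i+t_j}{4Z}\,M(\{i\},\{j\})\ \geq\ 0.$$
\end{Lemma}

Recall that a polynomial is \emph{stable} if it does not vanish when all of its variables have positive imaginary part. We will use two known facts.
\begin{enumerate}[(a)]
\item The class consisting of the stable polynomials and $0$ is closed under limits of bounded degree, differentiation, setting a variable to $0$, multiplying a variable by a positive number, and identifying two variables. See \cite[Section 2]{Wag}.
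\item Let $f$ be a multiaffine stable polynomial with non-negative coefficients, and let $f'$ be obtained from $f$ by exchanging two variables. Then $(1-p)f+pf'$ is stable for $0\leq p\leq1$. This is a theorem of J.~Borcea, P.~Br\"and\'en and T.~Liggett \cite[Theorem 4.20]{BBL}.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{correlation}] Consider the multiaffine polynomial
$$F_M=\sum_{\sigma,\tau\subseteq\Omega}M(\tau,\sigma)\prod_{k\in\tau}x_k\prod_{k\notin\sigma}y_k.$$
The polynomial $F_I=\prod_k(x_k+y_k)$ is stable, and multiplying an operator on the left by $T_{kl}$ exchanges $x_k$ and $x_l$ in its polynomial. So $F_M$ is stable by (a) and (b).

For each $k\neq i,j$ in turn, substitute $(x_k,y_k)=(t_kw,w)$ and take the coefficient of $w$. This keeps the terms with $k\in\sigma\cap\tau$, with weight $t_k$, and the terms with $k\notin\sigma\cup\tau$, with weight $1$. To describe the result, for $\alpha,\alpha'\subseteq\{i,j\}$ put
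$$R(\alpha,\alpha')=\sum_{\rho\subseteq\Omega\setminus\{i,j\}}M(\rho\cup\alpha,\rho\cup\alpha')\prod_{k\in\rho}t_k.$$
Let $a,b,c,e$ be the diagonal entries of $R$ at $\emptyset,\{i\},\{j\},\{i,j\}$ respectively, and let $r=R(\{i\},\{j\})=R(\{j\},\{i\})$. All other entries vanish. We have arrived at the quadratic form
$$f=a\,y_iy_j+b\,x_iy_j+c\,x_jy_i+e\,x_ix_j+r\,(x_iy_i+x_jy_j).$$
Its coefficients are non-negative and $a\geq M(\emptyset,\emptyset)>0$, so $f$ is stable by (a). Put $A=\sqrt{ae}$ and $B=\sqrt{bc}$. We claim that
\begin{equation}\label{triangle}
B\leq A+r.
\end{equation}

Let $N$ be the Hessian of $f$ and let $\mathbf 1$ be the all-ones vector, so that $f(\mathbf 1)>0$. If $f$ were positive definite on a plane, then this plane would contain a vector $v\neq0$ with $v^TN\mathbf 1=0$. But then $f(v+\sqrt{-1}\,\kappa\mathbf 1)=f(v)-\kappa^2f(\mathbf 1)$ would vanish for some $\kappa>0$, contradicting stability. So $N$ has exactly one positive eigenvalue, and $\det N\leq0$. On the other hand,
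$$\det N=\begin{vmatrix}0&e&r&b\\ e&0&c&r\\ r&c&0&a\\ b&r&a&0\end{vmatrix}=(A+B+r)(A+B-r)(B-A+r)(B-A-r).$$
If \eqref{triangle} failed, then all four factors would be positive. This proves the claim.

Now we compute the correlation. We have $Z=a+t_ib+t_jc+t_it_je$. Since $M$ and $X$ preserve $|\sigma|$, the $x$ and $y$ coordinates of $\av{\bs_i}$ and $\av{\bs_j}$ are zero. On the factors $i$ and $j$, the operator $s^x_is^x_j+s^y_is^y_j$ has the entry $\frac12$ at $(\{i\},\{j\})$ and at $(\{j\},\{i\})$, and is zero elsewhere. Hence
$$\av{s^x_is^x_j+s^y_is^y_j}=\frac{(t_i+t_j)r}{2Z},\qquad \av{s^z_is^z_j}-\av{s^z_i}\av{s^z_j}=\frac{t_it_j(A^2-B^2)}{Z^2}.$$
The inequality of arithmetic and geometric means gives $Z\geq2\sqrt{t_it_j}\,(A+B)$. Together with \eqref{triangle} it yields
$$t_it_j(B^2-A^2)\leq t_it_j\,r(A+B)\leq\tfrac12\sqrt{t_it_j}\,rZ\leq\tfrac14(t_i+t_j)rZ.$$
So the correlation is at least $(t_i+t_j)r/(4Z)$. Finally, $r\geq M(\{i\},\{j\})$, by taking $\rho=\emptyset$.
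\end{proof}

We turn to the maximum principle. Let $S=\frac12$ and $\Omega=V_G$, and write $D_u=d_u+1$. For $\beta\geq0$ and $g=(g_u)\in\cP^{V_G}$ define
$$Z_G(\beta,g)=\tr\Big(e^{\beta Q_G}\bigotimes_ug_u\Big),\qquad z_u(\beta,g_u)=\tr\Big(e^{\beta Q_{K_{D_u}}}\,g_u^{\otimes D_u}\Big).$$
These numbers are positive, since each is the trace of a positive definite matrix times a non-zero positive semidefinite one. Let
\begin{equation}\label{Phi}
\Phi(\beta,g)=\log Z_G(\beta,g)-\sum_u\frac1{D_u}\log z_u(\beta,g_u).
\end{equation}
Clearly $\Phi(0,g)=0$. The formula makes sense for all non-zero positive semidefinite $g_u$, and its value is unchanged if some $g_u$ is multiplied by a positive number.

We write $\av{\cdot}$ for the average \eqref{average} belonging to $Z_G$, and $\av{\cdot}_u$ for the one belonging to $z_u$. Put
$$\bm_u=\av{\bs_u},\qquad C_{uv}=\av{\bs_u\cdot\bs_v}-\bm_u\cdot\bm_v,\qquad W_u=\frac1{D_u}\av{Q_{K_{D_u}}}_u.$$
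Below, $\sum_{u<v}$ denotes a sum over all unordered pairs of distinct vertices.

\begin{Lemma}\label{maximum} If $g$ maximizes $\Phi(\beta,\cdot)$ on $\cP^{V_G}$, then
\begin{equation}\label{second}
\sum_{u<v}C_{uv}\leq\sum_u\Big(W_u-\frac{d_u}2|\bm_u|^2\Big).
\end{equation}
\end{Lemma}

\begin{proof} Fix a direction $a\in\{x,y,z\}$. For real $\varepsilon$ of either sign, the matrix
$$g_u(\varepsilon)=e^{\varepsilon s^a/2}g_ue^{\varepsilon s^a/2}$$
is non-zero and positive semidefinite. So replacing any of the $g_u$ by $g_u(\varepsilon)$ cannot increase $\Phi$. This is true even if some $g_u$ is singular.

First make this replacement at a single vertex $u$. At $\varepsilon=0$ the derivative of $\log Z_G$ is $\av{s^a_u}$, and the derivative of $\log z_u$ is $\av{Y^a}_u$, where $\bY$ is the total spin of the clique. The derivative of $\Phi$ vanishes for each $a$, so
\begin{equation}\label{first}
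\av{\bY}_u=D_u\bm_u.
\end{equation}

Next make the replacement at all vertices at once. Then $X=\bigotimes_ug_u$ becomes $e^{\varepsilon Y^a/2}Xe^{\varepsilon Y^a/2}$, where now $\bY$ is the total spin of $G$. Since $M=e^{\beta Q_G}$ commutes with $Y^a$, the partition function becomes $\tr(Me^{\varepsilon Y^a}X)$. The second derivative of its logarithm at $\varepsilon=0$ is $\av{(Y^a)^2}-\av{Y^a}^2$. The same computation applies to each clique. The second derivative of $\Phi$ is at most $0$, so summing over $a$ we get
$$\av{\bY\cdot\bY}-|\av{\bY}|^2\leq\sum_u\frac1{D_u}\Big(\av{\bY\cdot\bY}_u-|\av{\bY}_u|^2\Big).$$
By \eqref{dirac} the left-hand side equals $\sum_u(\frac34-|\bm_u|^2)+2\sum_{u<v}C_{uv}$. In the clique belonging to $u$ we have $\bY\cdot\bY=\frac34D_uI+2Q_{K_{D_u}}$. So by \eqref{first} the right-hand side equals $\sum_u(\frac34+2W_u-D_u|\bm_u|^2)$. Rearranging gives \eqref{second}.
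\end{proof}

Suppose that $g$ maximizes $\Phi(\beta,\cdot)$ and that all the $g_u$ are aligned. Differentiating \eqref{Phi} in $\beta$ with $g$ fixed, and then using \eqref{second}, we obtain
\begin{equation}\label{derivative}
\begin{split}
\frac{\partial\Phi}{\partial\beta}(\beta,g)&=\sum_{uv\in E_G}(C_{uv}+\bm_u\cdot\bm_v)-\sum_uW_u\\
&\leq-\sum_{\substack{u<v\\ uv\notin E_G}}C_{uv}-\frac12\sum_{uv\in E_G}|\bm_u-\bm_v|^2\ \leq\ 0.
\end{split}
\end{equation}
The last step is Lemma~\ref{correlation}.

We claim that $\Phi\leq0$ everywhere. If not, then there are $\beta_0>0$ and $\delta>0$ such that the continuous function $\Phi(\beta,g)-\delta\beta$ has a positive maximum on the compact set $[0,\beta_0]\times\cP^{V_G}$. Let it be attained at $(\beta,g)$. By Lemma~\ref{align}, replacing every $g_u$ by $g_u^*$ does not decrease $Z_G$ and does not change the $z_u$. So we may assume that the $g_u$ are aligned. Since $\Phi(0,\cdot)=0$ we have $\beta>0$, and comparing with smaller values of $\beta$ gives $\frac{\partial\Phi}{\partial\beta}(\beta,g)\geq\delta$. This contradicts \eqref{derivative}.

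To deduce the theorem, we may assume by symmetry that $h\geq0$. Take $g_u=\diag(1,e^{-h})$ for all $u$, which is a multiple of $e^{hs^z}$. As $Q_G$ commutes with $Y^z$, we have
$$\log Z(G)-\sum_u\frac1{D_u}\log Z(K_{D_u})=\Phi(\beta,g)\leq0.$$

If all components of $G$ are complete, then equality is clear. Conversely, suppose that equality holds for some $\beta>0$. Then $(\beta,g)$ is a global maximum of $\Phi$, so $\frac{\partial\Phi}{\partial\beta}(\beta,g)=0$. By \eqref{derivative} and Lemma~\ref{correlation} we get $e^{\beta Q_G}(\{u\},\{v\})=0$ for all distinct non-adjacent $u$ and $v$. On the span of the one-element sets, $e^{\beta Q_G}$ is a positive multiple of $e^{-\beta L/2}$, where $L$ is the Laplacian matrix of $G$. The $(u,v)$ entry of this matrix is positive whenever $u$ and $v$ lie in the same component. So every component is complete, and Theorem~\ref{main} is proved for $S=\frac12$.

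\begin{proof}[Proof of Corollary~\ref{interchange}] We use the representation of B.~T\'oth \cite{Toth2}. By \eqref{dirac},
$$\Ex_G\,U_{\pi_t}=\exp\Big(t\sum_{uv\in E_G}(T_{uv}-I)\Big)=e^{-t|E_G|/2}e^{2tQ_G}.$$
Multiply by $\diag(1,\lambda)^{\otimes n}$ and take the trace. With $\lambda=e^{-h}$ this gives
$$\Ex_G\prod_\gamma(1+\lambda^{|\gamma|})=e^{-t|E_G|/2}\,\lambda^{n/2}\,Z_{1/2}(G;2t,h).$$
The $n$-th root of the prefactor is the same for all $d$-regular graphs, so Theorem~\ref{main} applies.
\end{proof}

\section{Extension}\label{extension}

The lemmas of the previous section were stated for all symmetric stirring operators, and this is enough to handle higher spins. At no extra cost we can let the spins, the couplings and the fields vary from place to place.

Let $V$ be a finite set, and give each $u\in V$ a spin $S_u\in\{\frac12,1,\dots\}$. For distinct $u,v\in V$ let $J_{uv}=J_{vu}\in[0,1]$. Choose integers $d_u\geq\sum_{v\neq u}J_{uv}$, and put $D_u=d_u+1$ and
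$$Q=\sum_{u<v}J_{uv}\,\bS_u\cdot\bS_v.$$

Replace each $u$ by a block $B_u$ of $2S_u$ points, and let $\Omega$ be the disjoint union of the blocks. The spin-$S_u$ representation is the symmetric subspace of $(\mathbb{C}^2)^{\otimes B_u}$, on which $\bS_u=\sum_{i\in B_u}\bs_i$. We use this formula to define $\bS_u$ and $Q$ on the whole of $(\mathbb{C}^2)^{\otimes\Omega}$. Let $P$ be the orthogonal projection onto the vectors that are symmetric in every block. It commutes with every $\bS_u$, and
\begin{equation}\label{casimir}
P\,\bS_u\cdot\bS_u=S_u(S_u+1)P.
\end{equation}
Moreover,
$$P=\lim_{\kappa\to\infty}\exp\Big(\kappa\sum_u\sum_{\{i,j\}\subseteq B_u}(T_{ij}-I)\Big),$$
where the inner sum is over pairs of distinct points. Thus $M=e^{\beta Q}P$ is a symmetric stirring operator.

For $g\in\cP^V$ put $X=\bigotimes_ug_u^{\otimes B_u}$ and $Z_V(\beta,g)=\tr(MX)$. This is positive: on the range of $P$, which is invariant under $X$, the operator $M$ is positive definite and $X$ is non-zero and positive semidefinite. Define $z_u(\beta,g_u)$ in the same way for the clique $K_{D_u}$, with all couplings $1$, all spins $S_u$ and all fields $g_u$. Define $\Phi$ by \eqref{Phi} with $Z_V$ in place of $Z_G$, and define $\bm_u$, $C_{uv}$ and $W_u$ as before, with $\bS_u$ in place of $\bs_u$. Again $\Phi(0,g)=0$. We check the three lemmas.
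\begin{enumerate}[(a)]
\item By Lemma~\ref{align}, aligning the fields does not decrease $Z_V$ and does not change the $z_u$.
\item For aligned fields and $u\neq v$ we have
$$C_{uv}=\sum_{i\in B_u}\sum_{j\in B_v}\big(\av{\bs_i\cdot\bs_j}-\av{\bs_i}\cdot\av{\bs_j}\big),$$
and each term is non-negative by Lemma~\ref{correlation}.
\item Replacing $g_u$ by $g_u(\varepsilon)$ changes $X$ to $e^{\varepsilon S^a_u/2}Xe^{\varepsilon S^a_u/2}$, and $M$ commutes with $\bY=\sum_u\bS_u$. So the proof of Lemma~\ref{maximum} applies. By \eqref{casimir}, the only change is that $\frac34$ becomes $S_u(S_u+1)$ on both sides, where it cancels. Hence \eqref{second} holds at every maximizer.
\end{enumerate}
Now $\sum_{u<v}J_{uv}\,\bm_u\cdot\bm_v\leq\sum_u\frac{d_u}2|\bm_u|^2$ by the choice of the $d_u$. So at an aligned maximizer of $\Phi(\beta,\cdot)$ we have
\begin{equation}\label{derivative2}
\frac{\partial\Phi}{\partial\beta}=\sum_{u<v}J_{uv}(C_{uv}+\bm_u\cdot\bm_v)-\sum_uW_u\leq-\sum_{u<v}(1-J_{uv})C_{uv}\leq0.
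\end{equation}
The compactness argument following \eqref{derivative} now shows that $\Phi\leq0$.

Finally, let $\bh_u\in\mathbb{R}^3$ and take $g_u=e^{\bh_u\cdot\bs}$. Then $X=\exp(\sum_u\bh_u\cdot\bS_u)$. Also $z_u(\beta,g_u)=Z_{S_u}(K_{D_u};\beta,|\bh_u|)$, since $z_u$ depends only on the eigenvalues of $g_u$. The Golden-Thompson inequality \cite{Gol,Tho} states that $\tr e^{A+B}\leq\tr(e^Ae^B)$ for Hermitian $A$ and $B$. Applying it on the range of $P$, we arrive at the following theorem.

\begin{Th}\label{weighted} Let $J_{uv}=J_{vu}\in[0,1]$, and let $d_u\geq\sum_{v\neq u}J_{uv}$ be integers. Then for arbitrary spins $S_u$, arbitrary fields $\bh_u\in\mathbb{R}^3$ and every $\beta\geq0$ we have
$$\tr\exp\Big(\beta\sum_{u<v}J_{uv}\,\bS_u\cdot\bS_v+\sum_u\bh_u\cdot\bS_u\Big)\leq\prod_uZ_{S_u}(K_{d_u+1};\beta,|\bh_u|)^{1/(d_u+1)},$$
where the trace is taken over $\bigotimes_u\mathbb{C}^{2S_u+1}$.
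\end{Th}

Taking $J$ to be the adjacency matrix of $G$ gives the inequality of Theorem~\ref{main} for every $S$. Suppose that equality holds there for some $\beta>0$ and $h\geq0$. As before, $\Phi$ then has a global maximum at $\beta$ and $g_u=\diag(1,e^{-h})$. By \eqref{derivative2} and Lemma~\ref{correlation}, $M(\{i\},\{j\})=0$ whenever $i\in B_u$ and $j\in B_v$ with $u,v$ distinct and non-adjacent. Since $P(\{j\},\{j\})>0$ and all entries are non-negative, also $e^{\beta Q}(\{i\},\{j\})=0$. So $i$ and $j$ lie in different components of the graph obtained from $G$ by blowing up each vertex to its block. Therefore $u$ and $v$ lie in different components of $G$. This completes the proof of Theorem~\ref{main}.

\begin{Rem} When all the $g_u$ equal $e^{hs^z}$, the average \eqref{average} of an operator commuting with $Y^z$ is its expectation in the Gibbs state. So (b) shows that on every graph, for every spin, temperature and uniform field, the Gibbs state satisfies
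$$\av{\bS_u\cdot\bS_v}\geq\av{\bS_u}\cdot\av{\bS_v}\qquad(u\neq v).$$
\end{Rem}

Theorem~\ref{main} also locates the pressure of every regular graph. For $0\leq m\leq S$ and $b\geq0$ let
$$\eta(m)=\inf_{\mu\in\mathbb{R}}\Big(\log\sum_{k=-S}^Se^{\mu k}-\mu m\Big),\qquad p_{\mathrm{MF}}(b,h)=\max_{0\leq m\leq S}\Big(\frac{bm^2}2+|h|m+\eta(m)\Big).$$
The second quantity is the pressure predicted by mean-field theory.

\begin{Cor}\label{meanfield} Let $G$ be a $d$-regular simple graph on $n$ vertices, where $d\geq1$. Then for all $b\geq0$ and $h\in\mathbb{R}$ we have
$$0\leq\frac1n\log Z_S(G;b/d,h)-p_{\mathrm{MF}}(b,h)\leq\frac{2\log\big((d+1)S+1\big)}{d+1}.$$
\end{Cor}

\begin{proof} Assume that $h\geq0$. For $m<S$, there is a one-site state proportional to $e^{\mu S^z}$ that has magnetization $m$, and its entropy is $\eta(m)$. The Gibbs variational principle, applied to the product of these states, gives the lower bound.

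For the upper bound it suffices by Theorem~\ref{main} to consider $K_D$ with $D=d+1$. Here $2Q_{K_D}=\bY\cdot\bY-DS(S+1)I$, so
$$Z_S(K_D;b/d,h)=\sum_jN_j\exp\Big(\frac b{2d}\big(j(j+1)-DS(S+1)\big)\Big)\sum_{k=-j}^je^{hk}.$$
The sum is over the non-negative numbers $j=DS,DS-1,\dots$, and $N_j$ is the multiplicity of total spin $j$. Write $j=Dm$. The number $N_j$ is at most the dimension of the eigenspace $Y^z=j$, which is at most $e^{D\eta(m)}$ by Markov's inequality. Since $m\leq S$, we have
$$j(j+1)-DS(S+1)=D\big(dm^2+m(m+1)-S(S+1)\big)\leq Ddm^2.$$
So the term with index $j$ is at most $(2j+1)e^{Dp_{\mathrm{MF}}(b,h)}$. Finally, $\sum_j(2j+1)\leq(DS+1)^2$.
\end{proof}

The upper bound is optimal up to a factor of $2$. Indeed, take $G=K_{d+1}$ and $h=0$, and let $b\to\infty$. The difference then tends to $\log(2(d+1)S+1)/(d+1)$, by counting the ground states. For comparison, the theorem of F.~Brand\~ao and A.~Harrow \cite{BH}, which applies to all two-body interactions, approximates the ground state energy by product states with error $O(d^{-1/3})$.

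\section{On a theorem of Sah, Sawhney, Stoner and Zhao}\label{comparison}

Theorems~\ref{classical} and~\ref{main} have the same shape, so one may wonder whether the Heisenberg partition function is of the form $\hom(G,H)$ for some cleverly chosen $H$. It is not. Let $P_3$ be the path on three vertices. For every $H$, even with vertex weights or infinitely many spins, the Cauchy-Schwarz inequality gives
$$\hom(K_2,H)^2\leq\hom(K_1,H)\hom(P_3,H).$$
Now take $S=\frac12$ and $h=0$, and put $y=e^{-\beta/2}$. The values of $e^{-\beta|E_G|/4}Z(G)$ on $K_1$, $K_2$ and $P_3$ are $2$, $3+y^2$ and $4+2y+2y^3$. Since
$$(3+y^2)^2-2(4+2y+2y^3)=(1-y)^4,$$
the Cauchy-Schwarz inequality is violated at every $\beta>0$.

The proof of Theorem~\ref{classical} in \cite{SSSZ} fixes the spin of a vertex of maximum degree, deletes that vertex, and absorbs its effect into the fields of its neighbors. The example shows why this step has no quantum analogue: the two ends of $P_3$ cannot be made conditionally independent. What we keep from \cite{SSSZ} is the idea of strengthening the statement by vertex-dependent fields. Our argument also gives a short proof of Theorem~\ref{classical} for the Ising model. For this one uses the interaction $s^z_us^z_v$, diagonal matrices $g_u$ and only the direction $a=z$, and the FKG inequality takes the place of Lemmas~\ref{align} and~\ref{correlation}.

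Comparing logarithmic derivatives of partition functions is the idea behind the occupancy method \cite{DJPR,CPT}. That method needs a comparison for all values of the parameters, whereas \eqref{derivative} is needed only at the worst choice of fields. Maximum principles have recently been used to prove correlation inequalities for classical ferromagnets by O.~Abdelghani, R.~Bauerschmidt, T.~Bodineau and B.~Dagallier \cite{ABBD}.

The stability of $F_M$ is not new. It is a form of the Lee-Yang theorem of T.~Asano \cite{Asa} and of M.~Suzuki and M.~Fisher \cite{SF}, and of the preservation of stability by the exclusion process \cite{BBL}. See \cite{BGLW} for a recent algorithmic use. The fact that a stable quadratic form with non-negative coefficients has one positive eigenvalue is from \cite{COSW}. We have not found the consequence drawn in Lemma~\ref{correlation} in the literature.

\section{Conjectures}

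For an integer $\theta\geq3$, the expectation of $\theta^{c(\pi_t)}$ is, up to normalization, the partition function of the $SU(\theta)$ ferromagnet. Our proof of Lemma~\ref{correlation} is special to $\theta=2$, but we expect its consequence to persist.

\begin{Conj} Let $G$ be a $d$-regular simple graph on $n$ vertices. Then for every integer $\theta\geq3$ and every $t\geq0$
$$\Ex_G\,\theta^{c(\pi_t)}\leq\big(\Ex_{K_{d+1}}\theta^{c(\pi_t)}\big)^{n/(d+1)}.$$
\end{Conj}

The interaction $s^x_us^x_v+s^y_us^y_v+\Delta s^z_us^z_v$ connects the Heisenberg model at $\Delta=1$ with the Ising model at $\Delta=\infty$. The complete graph is now known to be extremal at both ends.

\begin{Conj} For every $\Delta\geq1$, $\beta\geq0$ and $h$, the graph $K_{d+1}$ maximizes the partition function per vertex of this model among $d$-regular simple graphs.
\end{Conj}

Some restriction on $\Delta$ is necessary. For $\Delta=0$ the largest eigenvalue of the total interaction is $\sqrt2$ on $C_4$ and $1$ on $K_3$. As $\sqrt2/4>1/3$, the graph $C_4$ wins at $h=0$ and low temperature.

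Our last conjecture concerns the antiferromagnet, and is a quantum version of the theorem of Kahn and Zhao. At the level of ground state energies it is true, since $K_{d,d}$ attains the bound of P.~W.~Anderson \cite{And}.

\begin{Conj} Let $G$ be a $d$-regular simple graph on $n$ vertices. Then for every $\beta<0$
$$Z_S(G;\beta,0)\leq Z_S(K_{d,d};\beta,0)^{n/(2d)}.$$
\end{Conj}

\end{document}
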